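\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Strange non-chaotic attractors in the Arnold family]{Multiscale analysis for forced circle maps and strange non-chaotic attractors in the Arnold family}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the quasi-periodically forced Arnold circle map with sinusoidal forcing has strange non-chaotic attractors, as predicted numerically by Ding, Grebogi and Ott. For every subcritical nonlinearity, almost every frequency and large forcing amplitude, this holds for all values of the drift outside a superpolynomially small set. For slow Diophantine forcing of amplitude at least one, it holds outside an exponentially small set. The proof carries Kr\"uger's multiscale analysis with elimination of energies from Schr\"odinger operators to nonlinear circle maps.
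\end{abstract}

\maketitle

\section{Introduction}

A circle map driven by an irrational rotation is a standard model of an oscillator subject to two incommensurate frequencies. Let $\T=\R/\Z$ and consider on $\T^2$ the skew product
\be\label{eq:F}
 F(\theta,x)=\big(\theta+\omega,\ f(x)+\tau+g(\theta)\big),\qquad f(x)=x+\frac{a}{2\pi}\sin(2\pi x).
\ee
Here $\omega$ is an irrational frequency, $0<a<1$ is the nonlinearity, $\tau$ is the drift and $g:\T\to\R$ is the forcing. The choice
\be\label{eq:g}
 g(\theta)=b\sin(2\pi\theta)
\ee
gives the quasi-periodically forced Arnold circle map.

An \emph{invariant graph} is a measurable $\varphi:\T\to\T$ such that $F(\theta,\varphi(\theta))=(\theta+\omega,\varphi(\theta+\omega))$ for almost every $\theta$. Its Lyapunov exponent is
\be
 \lambda(\varphi)=\int_\T\log f'(\varphi(\theta))\,d\theta .
\ee
If $\lambda(\varphi)<0$ and $\varphi$ does not agree almost everywhere with a continuous function, then $\varphi$ is a \emph{strange non-chaotic attractor} (SNA). The name goes back to \cite{gopy}.

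Ding, Grebogi and Ott \cite{dgo} concluded from numerical experiments that \eqref{eq:F}--\eqref{eq:g} has an SNA for a set of parameters of positive measure; see also \cite{fkp,gfps}. This has been proved for modified models. To our knowledge it has remained open for the original one. We prove it in Theorems~\ref{thm:large} and~\ref{thm:slow}, and we show that in two regimes nearly every drift gives an SNA.

The method comes from Kr\"uger's work \cite{kr} on ergodic Schr\"odinger operators, which builds on \cite{bo}. Kr\"uger runs a multiscale analysis without a Wegner estimate, by using Markov's inequality to discard a small set of energies at every scale. He obtains the initial scale by comparison with a random model, when blocks of the potential are independent. For \eqref{eq:F} there is no operator, and we have no Thouless formula at our disposal. The elimination survives nevertheless, because it needs only monotonicity in a parameter. The drift takes the place of the energy.

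We state the results on the Arnold map in the next section. The general criterion behind them is in Section~\ref{sec:results}.

\section{The forced Arnold map}

We begin with what is known. Herman \cite{he} constructed SNAs for projective actions of $SL(2,\R)$ cocycles, using subharmonicity. Young \cite{yo} and Bjerkl\"ov \cite{bj} treated such cocycles by parameter exclusion. Keller \cite{ke} treated the non-invertible pinched maps of \cite{gopy}.

The closest results are due to J\"ager \cite{j1,j2}, who extended parameter exclusion to nonlinear circle maps; see also Wang and J\"ager \cite{wj}. They give SNAs on parameter sets of positive measure. They require strong contraction and expansion, and a forcing that carries the contracting region across the expanding one within a short range of $\theta$. For the Arnold nonlinearity this is arranged by replacing \eqref{eq:g} with a sharply peaked or nearly step-like function. The sinusoid is not covered.

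Lift the second coordinate of \eqref{eq:F} to $\R$. By \cite{he}, the fibered rotation number $\rho(\tau)=\lim_n x_n/n$ exists and does not depend on the initial point. It is non-decreasing in $\tau$. We say that $\tau$ is \emph{mode-locked} if $\rho$ is constant near $\tau$, and we write $\Sigma$ for the closed set of drifts that are not mode-locked.

\begin{definition}\label{def:strange}
We call $\tau$ \emph{strange} if $\tau\in\Sigma$ and $F$ has an SNA $\varphi$ that attracts Lebesgue almost every point. The latter means that $\dist(x_n,\varphi(\theta+n\omega))\to0$ for almost every $(\theta,x_0)\in\T^2$.
\end{definition}

Our main result concerns a fixed frequency and a large amplitude.

\begin{theorem}\label{thm:large}
Let $0<a<1$ and let $g$ be given by \eqref{eq:g}. For almost every $\omega$ and every $\kappa\ge4$ there is $b_0$ such that, for $b\ge b_0$, all $\tau\in[0,1]$ outside a set of measure at most $b^{-\kappa}$ are strange. Uniformly in these $\tau$, the SNA satisfies
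\be\label{eq:lyap}
 \lambda(\varphi)=\log\frac{1+\sqrt{1-a^2}}{2}+o(1),\qquad b\to\infty .
\ee
\end{theorem}

In particular, the mode-locked drifts have superpolynomially small measure as $b\to\infty$. The nonlinearity may be arbitrarily weak.

We do not know whether the golden mean, which is customary in numerical work, belongs to the set of frequencies in Theorem~\ref{thm:large}. The second theorem has an explicit arithmetic condition and allows moderate amplitudes. We write $\|\cdot\|$ for the distance to $\Z$.

\begin{theorem}\label{thm:slow}
Let $0<a<1$ and $b\ge1$, and let $g$ be given by \eqref{eq:g}. There are $c_2,\omega_0>0$ such that the following holds. If $0<\omega<\omega_0$ and
\be\label{eq:dcslow}
 \|k\omega\|\ge \E^{-c_2/\omega}k^{-2},\qquad k\ge1,
\ee
then all $\tau\in[0,1]$ outside a set of measure at most $\E^{-c_2/\omega}$ are strange.
\end{theorem}

Condition \eqref{eq:dcslow} holds on a set of density one at $\omega=0$. It also holds for $\omega=1/(n+\sqrt2)$ with $n$ large.

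\section{Statement of the results}\label{sec:results}

From now on $a$ is fixed. Unless we say otherwise, constants $c,C$ and those in $O(\cdot)$ depend only on $a$. We will use that $1-a\le f'\le2$, and that $\log f'$ and $\log(f^{-1})'$ are Lipschitz.

Let $t=(t_k)_{k\in\Z}$ be a real sequence, whose entries we call \emph{phases}. An \emph{orbit} is a real sequence with
\be
 x_{k+1}=f(x_k)+t_k .
\ee
For $m,n\in\Z$, let $X_{m,n}$ be the map $x_m\mapsto x_n$. It is an increasing diffeomorphism that commutes with integer translations, so it also acts on $\T$. For $m<n$ it is non-decreasing in every phase. When $t_k=\tau+g(\theta+k\omega)$ we may write $X^{\theta,\tau}_{m,n}$. A real number is said to lie in an arc of $\T$ if its projection does.

The following notion replaces the decay of the Green's function.

\begin{definition}\label{def:funnel}
A time interval $[p,q]$ is an \emph{$\eta$-funnel} if there are closed arcs $R,A\subset\T$ of length at most $\eta$ with
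\be
 X_{p,q}(\T\setminus R)\subset A,\qquad\text{or equivalently}\qquad X_{q,p}(\T\setminus A)\subset R.
\ee
The arcs are regarded as part of the funnel. The funnel is \emph{marked} if $0\notin R\cup A$. Two funnels $[p_1,q_1]$ and $[p_2,q_2]$ with $p_2\ge q_1+2$ are \emph{linked} if $X_{q_1,p_2}(A_1)$ meets $R_2$.
\end{definition}

A link is a finite version of the sink-source orbits of \cite{j1}. In the Schr\"odinger setting it would be an approximate eigenfunction. Our criterion involves one scale only.

\begin{theorem}\label{thm:main}
There is $N_*=N_*(a)$ with the following property. Let $N\ge N_*$ be an integer, let $g:\T\to\R$ have Lipschitz constant at most $N$, and let $\|k\omega\|\ge1/(Nk^2)$ for all $k\ge1$. Assume that for every $\tau\in\R$:
\begin{enumerate}
 \item[(H1)] for every $\theta$, the interval $[0,N]$ contains an $N^{-300}$-funnel;
 \item[(H2)] for some $\theta$, there are two linked $N^{-300}$-funnels.
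\end{enumerate}
Then all $\tau\in[0,1]$ outside a set of measure at most $1/N$ are strange.

Moreover, for each of these $\tau$ and all $\theta$ outside a set of measure at most $1/N$, every $N^{-300}$-funnel $[p,0]\subset[-N,0]$ satisfies $\dist(\varphi(\theta),A)\le1/N$.
\end{theorem}

The next two propositions verify the hypotheses for the forcing \eqref{eq:g}.

\begin{proposition}\label{prop:slow}
Let $b\ge1$. There are $c_2,\omega_0>0$, depending on $a$ and $b$, such that (H1) and (H2) hold for all $\tau$ if $0<\omega<\omega_0$ and $N=\lceil\E^{c_2/\omega}\rceil$.
\end{proposition}

\begin{proposition}\label{prop:large}
For almost every $\omega$, every $\kappa\ge4$ and all large $b$, (H1) and (H2) hold for all $\tau$ with $N=\lceil b^\kappa\rceil$. In addition, for each $\tau$ there is a function $\alpha:\T\to\T$ such that
\begin{enumerate}
 \item $\int\log f'(\alpha(\theta))\,d\theta=\int_0^1\log f'(x)\,dx+o(1)$;
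 \item for $\theta$ outside a set of measure $o(1)$, there is an $N^{-300}$-funnel $[p,0]\subset[-N,0]$ whose arc $A$ lies within $o(1)$ of $\alpha(\theta)$.
\end{enumerate}
Here $o(1)$ refers to $b\to\infty$ and is uniform in $\tau$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:large} and \ref{thm:slow}]
In both cases $N\ge\max(N_*,2\pi b)$ once $b$ is large, respectively $\omega$ is small. The arithmetic hypothesis of Theorem~\ref{thm:main} follows from \eqref{eq:dcslow} in the slow case. In the other case it holds for almost every $\omega$ and all large $N$. So Theorem~\ref{thm:main} applies.

In the setting of Theorem~\ref{thm:large}, its last assertion and (ii) show that $\dist(\varphi,\alpha)=o(1)$ outside a set of measure $o(1)$. Now \eqref{eq:lyap} follows from (i) and $\int_0^1\log(1+a\cos2\pi x)\,dx=\log\frac{1+\sqrt{1-a^2}}2$.
\end{proof}

The remaining sections are arranged as follows. Section~\ref{sec:elim} contains the elimination of drifts and the distortion estimates. Section~\ref{sec:step} contains the multiscale step, which is iterated in Section~\ref{sec:induct}. Section~\ref{sec:lock} bounds the measure of the mode-locked drifts, and Section~\ref{sec:proofmain} completes the proof of Theorem~\ref{thm:main}. Proposition~\ref{prop:slow} is proved in Section~\ref{sec:slow}, and Proposition~\ref{prop:large} in Sections~\ref{sec:iid} and~\ref{sec:large}.

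\section{Elimination of drifts and distortion}\label{sec:elim}

\begin{definition}
The \emph{reference orbits} of $[m,n]$ are $x_k=X_{m,k}(0)$ and $y_k=X_{n,k}(0)$. For $D\ge1$, we call $[m,n]$ \emph{$D$-non-resonant} if
\be
 X_{k,l}'(x_k)\le D\quad\text{and}\quad X_{l,k}'(y_l)\le D\qquad\text{for all } m\le k\le l\le n.
\ee
Otherwise we call it \emph{$D$-resonant}.
\end{definition}

In \cite{kr}, resonant energies are rare because a box has few eigenvalues. Here the reason is that an orbit makes few additional turns as $\tau$ runs through $[0,1]$.

\begin{lemma}\label{lem:wegner}
Let $t$ be any sequence and $L=n-m$. The set of $\tau\in[0,1]$ for which $[m,n]$ is $D$-resonant for the phases $t_k+\tau$ has measure at most $3L^2/D$.
\end{lemma}

\begin{proof}
By the chain rule,
$$
 \partial_\tau x_l=\sum_{k=m+1}^{l}X'_{k,l}(x_k),\qquad -\partial_\tau y_k=\sum_{l=k+1}^{n}X'_{l,k}(y_l).
$$
All terms are positive. Since $f'\le2$, we get $X'_{k,l}(x_k)\le2\partial_\tau x_l$ for $m\le k<l$. Raising $\tau$ by one raises $x_l$ by $l-m$ and lowers $y_k$ by $n-k$. Hence both sums have integral at most $L$ over $\tau\in[0,1]$. Apply Markov's inequality to each of them, and sum over $l$ and $k$ respectively.
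\end{proof}

Non-resonance is stable under perturbations of polynomial size. For a small constant $c_1>0$, put
\be
 w(D,L)=\frac{c_1}{DL^2}.
\ee

\begin{lemma}\label{lem:dist}
Let $[m,n]$ be $D$-non-resonant for $t$, and put $w=w(D,n-m)$. Let $\tilde x$ be an orbit for phases $\tilde t$. Suppose that $|\tilde t_k-t_k|\le w$ for $m\le k<n$, and that $|\tilde x_p-x_p|\le w$ for some $p\in[m,n]$. Then for $p\le k\le l\le n$,
\be
 |\tilde x_l-x_l|\le\frac18,\qquad \frac12\le\frac{\tilde X'_{k,l}(\tilde x_k)}{X'_{k,l}(x_k)}\le2 .
\ee
The same holds for $y$ with time reversed. In particular, $[m,n]$ is $2D$-non-resonant for $\tilde t$.
\end{lemma}

\begin{proof}
Let $L=n-m$ and $d_l=\tilde x_l-x_l$. Then $d_{l+1}=f'(\xi_l)d_l+\tilde t_l-t_l$, with $\xi_l$ between $x_l$ and $\tilde x_l$.

Suppose that $|d_k|\le4DLw$ for $p\le k\le l$. A product of consecutive factors $f'(\xi_k)$, or $f'(\tilde x_k)$, with $p\le k\le l$ then differs from the corresponding product of the $f'(x_k)$ by a factor of at most $\exp(CDL^2w)=\exp(Cc_1)\le2$. Solving the recursion gives $|d_{l+1}|\le2D(L+1)w\le4DLw$. This closes the induction, and $4DLw\le4c_1\le1/8$. For $y$, argue in the same way with $y_k=f^{-1}(y_{k+1}-t_k)$.
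\end{proof}

We also need two standard facts.

\begin{lemma}\label{lem:stable}
Given $D,\gamma>0$, there is $r_0>0$ with the following property. If $X'_{0,n}(x_0)\le D\E^{-\gamma n}$ for $0\le n\le L$, and $J\ni x_0$ is an interval of length at most $r_0$, then $|X_{0,n}(J)|\le2D\E^{-\gamma n}|J|$ for $0\le n\le L$. The same holds with time reversed.
\end{lemma}

\begin{proof}
If the bound holds before time $n$, then the distortion of $X_{0,n}$ on $J$ is at most $\exp(CDr_0\sum_{k\ge0}\E^{-\gamma k})$. This is at most $2$ for small $r_0$.
\end{proof}

\begin{lemma}\label{lem:hit}
Suppose that $\|k\omega\|\ge1/(Qk^2)$ for all $k\ge1$. For every $\theta$, the points $\theta+k\omega$ with $0\le k\le9Q/h^2$ meet every closed arc of length $h\le1$.
\end{lemma}

\begin{proof}
Take consecutive continued fraction denominators $q\le3/h<q'$. Then $q'\le1/\|q\omega\|\le9Q/h^2$. Any $q'$ consecutive points of the orbit leave gaps shorter than $3/q'<h$.
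\end{proof}

\section{The multiscale step}\label{sec:step}

In this section the phases are arbitrary. The interval $[m,n]$ is $D$-non-resonant, $x$ and $y$ are its reference orbits, $w=w(D,n-m)$, and $\eta\le w/2$. We first show that the reference orbits are contracted by every funnel.

\begin{lemma}\label{lem:pass}
Let $[p,q]\subset[m,n]$ be an $\eta$-funnel. Then the $w/2$-neighborhood of $x_p$ is disjoint from $R$, and $X'_{p,q}\le4\eta/w$ on it. In particular, $x_q\in A$. Likewise, the $w/2$-neighborhood of $y_q$ is disjoint from $A$, $X'_{q,p}\le4\eta/w$ on it, and $y_p\in R$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dist}, the image of $[x_p-w,x_p+w]$ under $X_{p,q}$ has length at most $1/4$. The image of $R$ has length at least $1-\eta$. So this interval contains no lift of $R$. As $|R|\le w/2$, it follows that $[x_p-w/2,x_p+w/2]$ is disjoint from $R$.

This smaller interval has length $w$ and is mapped into $A$. By Lemma~\ref{lem:dist}, $X'_{p,q}$ varies on it by a factor of at most $4$. The bound on the derivative follows. The proof for $y$ is the same.
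\end{proof}

\begin{proposition}\label{prop:step}
Let $M\ge0$. If $[m,n]$ contains $2M+1$ $\eta$-funnels with disjoint interiors, then $[m,n]$ is a marked $\eta'$-funnel, where
\be
 \eta'=2D\eta\,(4D\eta/w)^M .
\ee
Its arcs are $X_{p,m}(R)$ and $X_{q,n}(A)$, where $[p,q]$ is the middle funnel.
\end{proposition}

\begin{proof}
These two arcs have the mapping property of Definition~\ref{def:funnel}. They do not contain $0$, because $x_p\notin R$ and $y_q\notin A$.

The interval $[q,n]$ consists of $M$ funnels and $M+1$ gaps. Using Lemma~\ref{lem:pass} on the funnels and non-resonance on the gaps, we find $X'_{q,n}(x_q)\le D^{M+1}(4\eta/w)^M$. Since $x_q\in A$ and $|A|\le w$, Lemma~\ref{lem:dist} gives $|X_{q,n}(A)|\le\eta'$. The bound on $X_{p,m}(R)$ follows in the same way from $y$.
\end{proof}

\section{Inductive use of the multiscale step}\label{sec:induct}

In this section and the next two, we assume the hypotheses of Theorem~\ref{thm:main} and take $N$ large. For $j\ge0$, define
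\be
 N_j=N^{28^j},\qquad \eta_j=N_j^{-300},\qquad L_j=N_j^2,
\ee
\be
 \Theta_j=[-N_j^{-13},N_j^{-13}],\qquad T_j(\tau)=[\tau-N_j^{-12},\tau+N_j^{-12}].
\ee
By Lemma~\ref{lem:hit}, every orbit of the rotation enters $\Theta_j$ within $3N_j^{27}$ steps.

Kr\"uger's scheme uses blocks of varying length and needs no arithmetic assumption. We use Diophantine recurrence instead, because Section~\ref{sec:lock} requires funnels for \emph{every} $\theta$. It then suffices to eliminate drifts at the single point $\theta=0$.

Let $\mathcal G$ be the set of $\tau\in[0,1]$ such that, for $\theta=0$ and every $j$, the interval $[0,L_j]$ is $N_j^6$-non-resonant. By Lemma~\ref{lem:wegner},
\be\label{eq:G}
 |[0,1]\setminus\mathcal G|\le\sum_{j\ge0}3N_j^{-2}\le4N^{-2}.
\ee

\begin{proposition}\label{prop:induct}
Let $\tau\in\mathcal G$. Then for all $j\ge0$:
\begin{enumerate}
 \item[(A$_j$)] for every $\theta$ and every drift $\tau'$ with $|\tau'-\tau|\le1/N_j$, each time interval of length $N_j$ contains an $\eta_j$-funnel;
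 \item[(B$_j$)] for $(\theta,\tau')\in\Theta_j\times T_j(\tau)$, the interval $[0,L_j]$ is a marked $\eta_{j+1}$-funnel.
\end{enumerate}
\end{proposition}

\begin{proof}
Shifting time amounts to rotating $\theta$, so (A$_0$) follows from (H1).

Assume (A$_j$), and let $(\theta,\tau')\in\Theta_j\times T_j(\tau)$. The phases differ from those of $(0,\tau)$ by at most $2N_j^{-12}\le w(N_j^6,L_j)$. By Lemma~\ref{lem:dist}, $[0,L_j]$ is $D$-non-resonant with $D=2N_j^6$. By (A$_j$), it contains $N_j$ $\eta_j$-funnels with disjoint interiors. Moreover,
$$
 4D\eta_j/w(D,L_j)\le CN_j^{16-300}\le1/2 .
$$
Proposition~\ref{prop:step} with $M=\lfloor N_j/3\rfloor$ gives $\eta'\le2^{-M}\le\eta_{j+1}$. This is (B$_j$).

Finally, (B$_j$) implies (A$_{j+1}$), because $3N_j^{27}+L_j\le N_{j+1}$ and $1/N_{j+1}\le N_j^{-12}$.
\end{proof}

We now construct the attractor. Let $\Omega_j(\tau)$ be the set of $\theta$ for which some interval $[-m,0]$ with $N_j\le m\le N_{j+1}$ is $N_j^{90}$-resonant. By Lemma~\ref{lem:wegner} and Fubini's theorem,
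$$
 \int_0^1|\Omega_j(\tau)|\,d\tau\le3N_{j+1}^3N_j^{-90}=3N_j^{-6}.
$$
Let $\mathcal G'$ be the set of $\tau\in\mathcal G$ with $|\Omega_j(\tau)|\le N_j^{-3}$ for all $j$. Markov's inequality gives
\be\label{eq:Gprime}
 |\mathcal G\setminus\mathcal G'|\le4N^{-3}.
\ee

\begin{proposition}\label{prop:attr}
Let $\tau\in\mathcal G'$. For almost every $\theta$, the limit $\varphi(\theta)=\lim_{m\to\infty}X^{\theta,\tau}_{-m,0}(0)$ exists in $\T$. It is an invariant graph with $\lambda(\varphi)<0$, and it attracts almost every point. The last assertion of Theorem~\ref{thm:main} holds for $\tau$.
\end{proposition}

\begin{proof}
\emph{Convergence.} Let $\theta\notin\Omega_j$. By (A$_j$) there is an $\eta_j$-funnel $[p,q]\subset[-N_j,0]$. We have $w(N_j^{90},N_{j+1})=c_1N_j^{-146}\ge2\eta_j$. So Lemma~\ref{lem:pass} shows that $X_{-m,0}(0)\in X_{q,0}(A)$ for all $m\in[N_j,N_{j+1}]$. By Proposition~\ref{prop:step} with $M=0$, the arc $X_{q,0}(A)$ has length at most $N_j^{-200}$.

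Put $\Omega_j^*=\bigcup_{i\ge j}\Omega_i$, so that $|\Omega_j^*|\le2N_j^{-3}$. For $\theta\notin\Omega_j^*$ the limit exists, and
\be\label{eq:approx}
 \dist\big(\varphi(\theta),X_{-m,0}(0)\big)\le2N_j^{-200},\qquad m\ge N_j.
\ee
The definition of $\varphi$ makes it invariant.

If $\theta\notin\Omega_0^*$ and $[p,0]\subset[-N,0]$ is an $\eta_0$-funnel, then $X_{-N,0}(0)\in A$ by Lemma~\ref{lem:pass}. With \eqref{eq:approx}, this gives the last assertion of Theorem~\ref{thm:main}.

\emph{The exponent.} Let $x_k=X^{\theta,\tau}_{-2N,k}(0)$. By \eqref{eq:approx} and the rotation invariance of $d\theta$, we have $\lambda(\varphi)=\int\log f'(x_k)\,d\theta+O(N^{-3})$ for $-N\le k<0$. Summing over $k$,
$$
 N\lambda(\varphi)=\int_\T\log X'_{-N,0}(x_{-N})\,d\theta+O(N^{-2}).
$$
The integrand is always at most $N\log2$, so $\Omega_0$ contributes at most $N^{-2}$. For $\theta\notin\Omega_0$, split $[-N,0]$ into an $\eta_0$-funnel and two gaps. Lemma~\ref{lem:pass} gives
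$$
 X'_{-N,0}(x_{-N})\le N^{180}\cdot\frac{4\eta_0}{w(N^{90},2N)}\le N^{-27}.
$$
Hence $\lambda(\varphi)<0$.

\emph{The basin.} By Birkhoff's theorem and Lemma~\ref{lem:stable}, there is a measurable, almost everywhere positive function $r$ such that $(\theta,x)$ is attracted whenever $\dist(x,\varphi(\theta))<r(\theta)$.

For $\theta\notin\Omega_j^*$, Proposition~\ref{prop:step} shows that $[-N_j,0]$ is a marked $N_j^{-200}$-funnel. By \eqref{eq:approx}, $X_{-N_j,0}$ sends all points outside an arc of length $N_j^{-200}$ to within $3N_j^{-200}$ of $\varphi(\theta)$. So the measure of the set of points whose $N_j$-th iterate lies in $\{\dist(x,\varphi(\theta))<r(\theta)\}$ tends to one.
\end{proof}

\section{The measure of the mode-locked drifts}\label{sec:lock}

We show that $\Sigma$ is approximated at each scale by a union of polynomially many intervals. Finite-scale approximation is used in a similar way in \cite{dgsv} to study the spectrum of analytic Schr\"odinger operators. Here the approximation is provided by links.

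\begin{lemma}\label{lem:link}
Let $\eta<1/10$ and $\delta=4\eta$. Suppose that the $\eta$-funnels $[p_1,q_1]$ and $[p_2,q_2]$ are linked for $(\theta,\tau)$. Then:
\begin{enumerate}
 \item $\dist(\tau,\Sigma)\le\delta$;
 \item if both funnels are marked, then $X^{\theta,\tau'}_{p_1,q_2}(0)\in\Z$ for some $\tau'$ with $|\tau'-\tau|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be an orbit for $\tau$ with $z_{q_1}\in A_1$ and $z_{p_2}\in R_2$. Let $x^\pm$ be orbits for $\tau\pm\delta$ such that $x^-_{p_1}\le v\le x^+_{p_1}$ for some $v\notin R_1$. After adding an integer to $z$, we have $|X^{\theta,\tau}_{p_1,q_1}(v)-z_{q_1}|\le\eta$.

By monotonicity, $x^+_{q_1}\ge z_{q_1}-\eta$. Since $f'\le2$, this gives $x^+_{q_1+1}\ge z_{q_1+1}$. As $p_2\ge q_1+2$, we obtain $x^+_{p_2}\ge z_{p_2}+\delta$. In the same way, $x^-_{p_2}\le z_{p_2}-\delta$. So $[x^-_{p_2},x^+_{p_2}]$ contains a lift of $R_2$. Using monotonicity once more,
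\be\label{eq:turn}
 [x^-_{q_2},x^+_{q_2}]\ \text{ contains a lift of }\ \T\setminus A_2 .
\ee

For (ii), take $x^\pm_{p_1}=v=0$. Since $0\notin A_2$, the interval in \eqref{eq:turn} contains an integer. Now apply the intermediate value theorem.

For (i), start both orbits from an arbitrary common point at time $p_1-1$. Then $x^+_{p_1}-x^-_{p_1}=2\delta>\eta$, so a suitable $v$ exists. By \eqref{eq:turn},
$$
 x^+_{q_2+1}-x^-_{q_2+1}\ge1-2\eta+2\delta>1 .
$$
Thus $X^{\theta,\tau+\delta}_{p_1-1,q_2+1}>X^{\theta,\tau-\delta}_{p_1-1,q_2+1}+1$ on all of $\R$. By compactness, this persists on a neighborhood of $\theta$. The rotation returns to that neighborhood with bounded gaps, and one more turn is gained on each of a sequence of disjoint visits of positive density. Hence $\rho(\tau+\delta)>\rho(\tau-\delta)$, which proves (i).
\end{proof}

Put $\delta_j=4\eta_j$.

\begin{lemma}\label{lem:S}
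Let $\tau_0\in\mathcal G$, $j\ge0$ and $T=T_j(\tau_0)$. There is a union $S\subset T$ of at most $3N_{j+1}^2$ intervals such that:
\begin{enumerate}
 \item $\dist(\tau,\Sigma)\le\delta_{j+1}$ for all $\tau\in S$;
 \item $\dist(\sigma,S)\le\delta_{j+1}$ for all $\sigma\in\Sigma$ with $[\sigma-2\delta_{j+1},\sigma+2\delta_{j+1}]\subset T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L_j$. Let $S$ be the set of $\tau\in T$ for which there are $\theta\in\Theta_j$ and $n\in[L+2,N_{j+1}]$ with
$$
 \theta+n\omega\in\Theta_j\qquad\text{and}\qquad X^{\theta,\tau}_{0,n+L}(0)\in\Z .
$$
For fixed $n$, the admissible $\theta$ form a closed interval, possibly empty. As $(\theta,\tau)$ varies, each phase varies by less than one. So $X^{\theta,\tau}_{0,n+L}(0)$ takes at most $n+L+1$ integer values. A given value is taken for some $\theta$ exactly when it lies between the minimum and the maximum over $\theta$. Both are increasing in $\tau$, so this holds on an interval of drifts. This proves the bound on the number of intervals.

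Let $\tau\in S$. By (B$_j$), the intervals $[0,L]$ and $[n,n+L]$ are marked $\eta_{j+1}$-funnels. The orbit of $0$ starts outside the arc $R$ of the first and ends outside the arc $A$ of the second. So they are linked, and (i) follows from Lemma~\ref{lem:link}(i).

Suppose that (ii) fails for $\sigma$. Then there is an open interval $J\ni\sigma$ whose closed $\delta_{j+1}$-neighborhood lies in $T\setminus S$. Take $\theta=0$, and choose times $0=n_1<n_2<\cdots$ with $n_i\omega\in\Theta_j$ and $L+2\le n_{i+1}-n_i\le N_{j+1}$. For $\tau\in J$, all intervals $[n_i,n_i+L]$ are marked $\eta_{j+1}$-funnels. By Lemma~\ref{lem:link}(ii), no two consecutive ones are linked.

It follows by induction on $i$ that $X^{0,\tau}_{0,n_i+L}(0)$ lies in the arc $A$ of the $i$-th funnel. In particular, it is not an integer. By continuity, its integer part does not depend on $\tau\in J$. Letting $i\to\infty$, we see that $\rho$ is constant on $J$. This contradicts $\sigma\in\Sigma$.
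\end{proof}

\begin{proposition}\label{prop:lock}
We have $|\mathcal G\setminus\Sigma|\le N^{-2}$.
\end{proposition}

\begin{proof}
By (H2) and Lemma~\ref{lem:link}(i), every $\tau$ is within $\delta_0$ of $\Sigma$. Since $\Sigma$ is closed, $\mathcal G\setminus\Sigma$ is the union of the sets
$$
 \mathcal B_j=\{\tau\in\mathcal G:\ \delta_{j+1}<\dist(\tau,\Sigma)\le\delta_j\},\qquad j\ge0 .
$$
Choose at most $3N_j^{12}$ points $\tau_0\in\mathcal G$ such that every $\tau\in\mathcal G$ is within $N_j^{-12}/2$ of one of them.

Let $\tau\in\mathcal B_j$, let $\tau_0$ be such a point, and let $S$ be the set from Lemma~\ref{lem:S}. By part (i) of that lemma, $\tau\notin S$. By part (ii), applied to a point of $\Sigma$ nearest to $\tau$, we have $\dist(\tau,S)\le2\delta_j$. So $\tau$ is within $2\delta_j$ of an endpoint of one of the intervals of $S$. Therefore
$$
 |\mathcal B_j|\le CN_j^{12}N_{j+1}^2\delta_j\le CN_j^{68-300},
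$$
and we sum over $j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

By \eqref{eq:G}, \eqref{eq:Gprime} and Proposition~\ref{prop:lock}, the complement of $\mathcal G'\cap\Sigma$ in $[0,1]$ has measure at most $1/N$. Let $\tau\in\mathcal G'\cap\Sigma$, and let $\varphi$ be the graph from Proposition~\ref{prop:attr}. It remains to show that $\varphi$ has no continuous version.

Suppose it has one. That version is invariant for every $\theta$. By unique ergodicity and $\lambda(\varphi)<0$, there is $n$ with $X'_{0,n}(\varphi(\theta))<1/4$ for all $\theta$. Hence, for small $\varepsilon$, the map $F^n$ sends the fiberwise $\varepsilon$-neighborhood of the graph into its $\varepsilon/2$-neighborhood.

Let $\tau'$ be close to $\tau$. Start lifted orbits for $\tau$ and for $\tau'$ at the same point of the graph. By induction, they are within $\varepsilon$ of each other at all multiples of $n$. So $\rho(\tau')=\rho(\tau)$, which contradicts $\tau\in\Sigma$. \qed

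\section{The initial condition for slow forcing: Proof of Proposition~\ref{prop:slow}}\label{sec:slow}

On $\T$, the map $f$ has a repelling fixed point at $0$ and an attracting one at $1/2$. All other orbits run from the first to the second. Fix small closed intervals $U^-$ around $0$ and $U^+$ around $1/2$.

\begin{lemma}\label{lem:tongue}
There are $c_0,\gamma_0\in(0,1)$ such that $f+s$ maps $U^+$ into itself for $|s|\le c_0$, and such that the following holds. If $q-p$ is large and $\|t_l\|\le c_0$ for $p\le l<q$, then $[p,q]$ is an $\E^{-\gamma_0(q-p)}$-funnel with $R\subset U^-$ and $A\subset U^+$.
\end{lemma}

\begin{proof}
For small $c_0$, the maps $f+s$ contract $U^+$ into itself, and their inverses contract $U^-$ into itself. Both contractions are uniform. Decreasing $c_0$, we find $k_0$ such that every composition of $k_0$ of these maps sends $\T\setminus U^-$ into $U^+$. Place $k_0$ steps in the middle of $[p,q]$. Let $R$ be the preimage of $U^-$ under the earlier steps, and let $A$ be the image of $U^+$ under the later ones.
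\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Fix $\tau$. Since $b\ge1$, there are an integer $i$ and real numbers $\theta_1,\theta_2$ with
$$
 \tau+g(\theta_1)=i,\qquad \tau+g(\theta_2)=i+1,\qquad \theta_2\ge\theta_1+1 .
$$
Put $k=\lfloor c_0/(2\pi b\omega)\rfloor-1$ and $n=\lfloor(\theta_2-\theta_1)/\omega\rfloor$. For small $\omega$ we have $n\ge k+2$. For $\theta\in I=[\theta_1,\theta_1+\omega]$,
$$
 |t_l-i|\le c_0\quad\text{and}\quad|t_{n+l}-(i+1)|\le c_0,\qquad 0\le l\le k .
$$
By Lemma~\ref{lem:tongue}, $[0,k]$ and $[n,n+k]$ are $\E^{-\gamma_0k}$-funnels. For small $c_2$ and $\omega$ we have $\E^{-\gamma_0k}\le N^{-300}$ and $N\ge2/\omega+k$. Every orbit of the rotation enters $I$ within $2/\omega$ steps. This gives (H1).

Suppose that the two funnels are linked for no $\theta\in I$. Then every orbit that starts in $U^+$ at time $0$ lies in $U^++\Z$ at time $n+k$. Since $I\times U^+$ is connected, there is a single integer $m$ with
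$$
 X^{\theta,\tau}_{0,n+k}(U^+)\subset U^++m\qquad\text{for all }\theta\in I .
$$
Let $x$ be the orbit for $\theta_1$ with $x_0=1/2$. Then $x_1\in U^++i$ and $x_{n+k}\in U^++m$. The latter gives $x_{n+k+1}\in U^++m+i+1$. On the other hand,
$$
 x_{n+k+1}=X^{\theta_1+\omega,\tau}_{0,n+k}(x_1)\in U^++m+i .
$$
This contradiction proves (H2).
\end{proof}

\section{Independent phases}\label{sec:iid}

For large $b$, we will compare the phases with independent random variables that are uniform on $\T$. This section treats that random model. Distances between phase sequences are taken in the supremum metric modulo one.

\begin{lemma}\label{lem:iid1}
There are $p_0,\gamma\in(0,1)$ such that, for large $k$, the interval $[0,3k]$ contains an $\E^{-\gamma k}$-funnel with probability at least $p_0$.
\end{lemma}

\begin{proof}
Along a forward orbit with a fixed starting point, the points $x_1,x_2,\dots$ are independent and uniform on $\T$. Along a backward orbit, the same is true of the points $y_{l+1}-t_l$. By Jensen's inequality, $\int_0^1\log f'<0$ and $\int_0^1\log(f^{-1})'<0$.

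By the strong law of large numbers and Lemma~\ref{lem:stable}, there are $r_0,\gamma>0$ such that each of the following events has probability at least $1/2$. First, $k$ forward steps shrink the $r_0$-neighborhood of $1/2$ to length at most $\E^{-\gamma k}$. Second, $k$ backward steps do the same to the $r_0$-neighborhood of $0$.

Choose $k_0$ such that $f^{k_0}$ maps the complement of the $r_0$-neighborhood of $0$ into the $r_0/2$-neighborhood of $1/2$. With positive probability, $k_0$ given phases are so close to $0$ that their composition maps this complement into the $r_0$-neighborhood of $1/2$. Use the second event on $[0,k]$, this one on $[k,k+k_0]$, and the first on $[k+k_0,2k+k_0]$. The three events are independent.
\end{proof}

For large $k$, put
\be
 K=3k^2,\qquad \varrho=\E^{-\gamma k/2},\qquad r=\E^{-C_0K}.
\ee
We take $C_0\ge1$ so large that changing the phases by at most $r$ changes $X_{m,n}(x)$ by at most $\E^{-K}$ whenever $|n-m|\le K$.

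Let $I_i=[iK,(i+1)K]$ be the $i$-th \emph{block}, and let $Y_i=X_{iK,(i+1)K}$. Let $A_i$ and $R_i$ be the closed arcs of radius $\varrho$ around $Y_i(0)$ and $Y_i^{-1}(0)$.

\begin{definition}
The blocks $I_i$ and $I_{i+1}$ \emph{match} if
\begin{enumerate}
 \item $Y_l(\T\setminus R_l)\subset A_l$ for $l=i,i+1$;
 \item $A_i\cap R_{i+1}=\emptyset$;
 \item $Y_{i+1}'\le1/2$ on $A_i$, and $(Y_i^{-1})'\le1/2$ on $R_{i+1}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:chain}
Suppose that all neighbors among $I_{l-M},\dots,I_{l+M}$ match. Then the union of these blocks is a $2^{-M}$-funnel. Its arcs are the preimage $R$ of $R_l$ and the image $A$ of $A_l$. They satisfy $R\subset R_{l-M}$ and $A\subset A_{l+M}$.
\end{lemma}

\begin{proof}
By (i) and (ii), $Y_{i+1}(A_i)\subset A_{i+1}$ and $Y_i^{-1}(R_{i+1})\subset R_i$. By (iii), each of these steps at least halves lengths.
\end{proof}

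\begin{lemma}\label{lem:iid2}
For large $k$, there is an event $E_i$ that depends only on the phases of $I_i$ and $I_{i+1}$, has probability at least $1-\E^{-ck}$, and has the following property. The blocks $I_i$ and $I_{i+1}$ match for all phase sequences within distance $r$ of $E_i$.
\end{lemma}

\begin{proof}
Put $\eta=\E^{-\gamma k}$ and $D=\E^{\gamma k/10}$. Let $E_i$ be the event that both blocks contain an $\eta$-funnel, and that both blocks and their union are $D$-non-resonant.

By Lemma~\ref{lem:iid1}, a block contains no $\eta$-funnel with probability at most $(1-p_0)^k$. The law of the phases is unchanged when a constant $\tau$ is added to all of them. So Lemma~\ref{lem:wegner} bounds the probability of a resonance by $CK^2/D$. This gives the bound on the probability.

Now consider phases within $r$ of $E_i$. Enlarging the arcs $A$ by $\E^{-K}$, we see that both blocks contain a $2\eta$-funnel. By Lemma~\ref{lem:dist}, the three intervals are $2D$-non-resonant. Put $w=w(2D,2K)$ and $\eta'=8D\eta$. For large $k$,
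$$
 \eta'\le\varrho\le w/10 .
$$
By Proposition~\ref{prop:step} with $M=0$, each of the two blocks $I_l$ is a marked $\eta'$-funnel. Being marked, its arcs contain $Y_l^{-1}(0)$ and $Y_l(0)$ respectively. This gives (i).

The reference orbits of $I_i\cup I_{i+1}$ pass through $Y_i(0)$ and $Y_{i+1}^{-1}(0)$ at time $(i+1)K$. Apply Lemma~\ref{lem:pass} to the two funnels $I_i$ and $I_{i+1}$. It shows that these two points are more than $w/2$ apart, which gives (ii). It also gives (iii), because $4\eta'/w\le1/2$.
\end{proof}

\section{The initial condition at large amplitude: Proof of Proposition~\ref{prop:large}}\label{sec:large}

Let $t_l(\theta)=\tau+b\sin(2\pi(\theta+l\omega))$, and put $u=\log b$ and $\zeta=\E^{2\pi\I\omega}$. We first show that few of these phases behave like independent variables. This takes the place of the exact $K$-independence in \cite{kr}.

We use Nazarov's form of Tur\'an's lemma \cite{na}. It states that if $P(z)=\sum_l m_lz^l$ has at most $d$ non-zero terms and $E\subset\T$ has positive measure, then
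\be\label{eq:naz}
 \sum_l|m_l|\le(C/|E|)^{d-1}\sup_{\omega\in E}|P(\E^{2\pi\I\omega})|,
\ee
with an absolute constant $C$.

\begin{lemma}\label{lem:indep}
For almost every $\omega$ and all large $b$, the following holds. Let $\Lambda\subset[-u^2,u^2]$ be a set of at most $u^{1/4}$ integers, and let $\Phi:\T^\Lambda\to[0,1]$ have Lipschitz constant at most $\exp(u^{1/5})$. Then for every $\tau$ and every arc $\Theta\subset\T$,
\be
 \left|\int_\Theta\Phi\big((t_l(\theta))_{l\in\Lambda}\big)\,d\theta-|\Theta|\int_{\T^\Lambda}\Phi\right|\le\exp(-u^{1/5}).
\ee
\end{lemma}

\begin{proof}
For an integer $n$, consider the non-zero Laurent polynomials $P$ with at most $n^{1/4}$ terms, exponents in $[-n^2,n^2]$, and integer coefficients bounded by $2\exp(n^{1/4})$. For large $n$ there are at most $\exp(2n^{1/2})$ of them. By \eqref{eq:naz}, each satisfies $|P(\zeta)|\ge\E^{-n/3}$ for $\omega$ outside a set of measure $C\exp(-n^{3/4}/3)$.

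By the Borel--Cantelli lemma, for almost every $\omega$ and all large $n$, this bound holds for all such $P$. We take $n=\lceil u\rceil$ and obtain $b|P(\zeta)|\ge b^{1/2}$.

Replace $\Phi$ by its Fej\'er mean of degree $H=\lceil\exp(u^{1/4})\rceil$ in each variable. The uniform error is at most $C\exp(u^{1/5})\,|\Lambda|\,H^{-1}\log H$.

For a non-zero frequency vector $m$ of the Fej\'er mean, put $P(z)=\sum_lm_lz^l$. Then
$$
 \sum_lm_lt_l(\theta)=\text{const}+b|P(\zeta)|\sin\big(2\pi\theta+\arg P(\zeta)\big).
$$
By van der Corput's lemma, the integral of the corresponding character over $\Theta$ is at most $C(b|P(\zeta)|)^{-1/2}\le Cb^{-1/4}$. There are at most $\exp(2u^{1/2})$ such vectors. Both errors are therefore $o(\exp(-u^{1/5}))$.
\end{proof}

Fix $\omega$ as in the lemma, and assume also that $\|k\omega\|\ge1/(Qk^2)$ for some $Q$ and all $k\ge1$. Both conditions hold almost everywhere. We use the notation of Section~\ref{sec:iid} with
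\be
 k=\lceil(\log u)^2\rceil,\qquad M=\lceil500\kappa u\rceil .
\ee
For large $b$ we then have
$$
 2^{-M}\le N^{-300},\qquad M\E^{-ck}=o(1),\qquad K=O((\log u)^4).
$$
In particular, Lemma~\ref{lem:indep} applies to functions of $O(K)$ phases in $[-u^2,u^2]$ with Lipschitz constant $\E^{O(K)}$.

For an event $E$ depending on at most $2K$ phases, put
\be
 \psi_E(t)=\min\big(1,\ 2\dist(t,E)/r\big).
\ee
Its integral is at most the probability of the complement of $E$. If $\psi_E(t)<1$, then every sequence within $r/2$ of $t$ is within $r$ of $E$.

\begin{proof}[Proof of (i) and (ii) in Proposition~\ref{prop:large}]
Let $\alpha(\theta)=Y_{-1}(0)$. In the random model, $Y_{-1}(0)$ is uniform. So (i) follows from Lemma~\ref{lem:indep}, applied to an affine function of $\log f'(Y_{-1}(0))$.

Consider the $2M+1$ blocks that end at time $0$, and apply Lemma~\ref{lem:indep} to the $2M$ functions $\psi_{E_i}$. By Lemma~\ref{lem:iid2}, all neighbors match for $\theta$ outside a set of measure $2M(\E^{-ck}+\exp(-u^{1/5}))=o(1)$. Lemma~\ref{lem:chain} then gives (ii).
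\end{proof}

To obtain a link, we prescribe the phases near time $0$ and place a chain of matching blocks on each side.

Let $n_0=C_1K$, where $C_1$ is a large even integer depending only on $a$. The \emph{left chain} consists of the $2M+1$ blocks ending at $-n_0$. The \emph{right chain} consists of the $2M+1$ blocks starting at $n_0$. Both lie in $[-u^2,u^2]$. The \emph{central phases} are the $t_l$ with $-n_0\le l<n_0$. Their target values are $t^*_{-1}=-1/2$ and $t^*_l=0$ for $l\ne-1$.

Put $\mu=f'(1/2)=1-a$, $\nu=f'(0)=1+a$, and
\be\label{eq:W}
 W=\sum_{j\ge0}\mu^j\zeta^{-1-j}+\sum_{j\ge0}\nu^{-1-j}\zeta^j=\frac{\nu-\mu}{(\zeta-\mu)(\nu-\zeta)} .
\ee
Then $|W|\ge a/3$. Let $\Theta$ be an arc of length $1/3$ on which $\re(\E^{2\pi\I\theta}W)\ge a/6$.

\begin{lemma}\label{lem:theta0}
For large $b$ and every $\tau$, there is $\theta_0\in\Theta$ such that:
\begin{enumerate}
 \item the central phases at $\theta_0$ are within $r^2$ of $t^*$ modulo one;
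 \item for $|\theta-\theta_0|\le r/(4\pi b)$, both chains are $N^{-300}$-funnels as in Lemma~\ref{lem:chain}; the arc $A$ of the left chain lies in $[\frac1{10},\frac9{10}]$, and the arc $R$ of the right chain lies in $[-\frac25,\frac25]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the family of the $4M$ events $E_i$ belonging to the two chains, together with the two events
$$
 \big\{Y_{-C_1-1}(0)\in[\tfrac18,\tfrac78]\big\},\qquad\big\{Y_{C_1}^{-1}(0)\in[-\tfrac38,\tfrac38]\big\}.
$$
In the random model, these two have probabilities $3/4$ and $2f(3/8)\ge3/4$. Hence
$$
 \sum_{E\in\mathcal F}\int\psi_E\le\frac12+4M\E^{-ck}\le\frac34 .
$$
Let $\chi=\max(0,1-\dist(t,t^*)/r^2)$, regarded as a function of the central phases. Then $\int\chi\ge\frac12r^{4n_0}\ge\exp(-CK^2)$.

No event in $\mathcal F$ involves a central phase, so $\int\chi\psi_E=\int\chi\int\psi_E$. Applying Lemma~\ref{lem:indep} to $\chi$ and to each product $\chi\psi_E$, we get
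$$
 \int_\Theta\chi\Big(1-\sum_{E\in\mathcal F}\psi_E\Big)\,d\theta\ \ge\ \frac1{12}\exp(-CK^2)-(4M+3)\exp(-u^{1/5})\ >\ 0 .
$$
So at some $\theta_0\in\Theta$ we have $\chi>0$ and $\psi_E<1$ for all $E\in\mathcal F$. The first inequality gives (i).

For $\theta$ as in (ii), the phases differ from those at $\theta_0$ by at most $r/2$. They are therefore within $r$ of every event in $\mathcal F$. Now (ii) follows from Lemmas~\ref{lem:iid2} and~\ref{lem:chain}, since $\varrho+\E^{-K}=o(1)$.
\end{proof}

\begin{proof}[Proof of (H1) and (H2) in Proposition~\ref{prop:large}]
The right chain is an $N^{-300}$-funnel for all $\theta$ in an arc of length $r/(2\pi b)$. By Lemma~\ref{lem:hit}, every orbit of the rotation enters this arc within $b^3$ steps if $b$ is large. Since $b^3+u^2\le N$, (H1) follows.

For (H2), let $\theta=\theta_0+s/(2\pi b)$ with $|s|\le r/2$. After subtracting fixed integers from the central phases, the deviations $e_l=t_l(\theta)-t_l^*$ satisfy
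\be\label{eq:el}
 e_l=s\re\big(\E^{2\pi\I\theta_0}\zeta^l\big)+O(r^2),\qquad|e_l|\le r .
\ee
Let $x$ be the orbit through the center of the arc $A_l$ of the middle block of the left chain. Let $y$ be the orbit through the center of the arc $R_l$ of the middle block of the right chain. By Lemma~\ref{lem:chain}, $x_{-n_0}$ lies in the arc $A$ of the left chain, and $y_{n_0}$ lies in the arc $R$ of the right chain. We choose the lifts with $x_{-n_0}\in[\frac1{10},\frac9{10}]$ and $y_{n_0}\in[-\frac25,\frac25]$. They depend continuously on $s$.

After a bounded number of central steps, $x$ enters a fixed neighborhood of $1/2$ on which $f$ is a uniform contraction. If $C_1$ is large enough, then $\mu^{n_0/2}\le r$ and $x_l=1/2+O(r)$ for $-n_0/2\le l\le-1$. For these $l$ we have $f(x_l)=1/2+\mu(x_l-1/2)+O(r^2)$. Since $t^*_{-1}=-1/2$, solving the linear recursion gives
$$
 x_0=\sum_{0\le j<n_0/2}\mu^je_{-1-j}+O(r^2).
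$$
In the same way, for large $C_1$ we have $\nu^{-n_0/2}\le r$ and $y_l=O(r)$ for $0\le l\le n_0/2$. From $y_l=f^{-1}(y_{l+1}-e_l)$ we then obtain
$$
 y_0=-\sum_{0\le j<n_0/2}\nu^{-1-j}e_j+O(r^2).
$$
Combining these with \eqref{eq:W} and \eqref{eq:el}, we arrive at
\be
 x_0-y_0=s\re\big(\E^{2\pi\I\theta_0}W\big)+O(r^2).
\ee
The coefficient of $s$ is at least $a/6$. So for large $b$, the difference $x_0-y_0$ has opposite signs at $s=\pm r/2$, and it vanishes for some $s$ in between. For that $s$, a single orbit runs from the arc $A$ of the left chain to the arc $R$ of the right chain. The two funnels are linked, which proves (H2).
\end{proof}

\end{document}
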